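\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\e}{\varepsilon}
\newcommand{\sumK}{\sideset{}{^{(K)}}\sum}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Moments and multiplicities of sums of two prime squares}
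\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R_2(n)$ count the representations $n=p^2+q^2$ in primes $p\leq q$. For every integer $k\geq2$ we prove that
$$
\sum_{n\leq x}\binom{R_2(n)}{k}\sim c_{2,k}\,x(\log x)^{2^{k-1}-2k-1},
$$
with an explicit constant $c_{2,k}>0$. This gives an asymptotic formula for every moment of $R_2$. We also obtain an asymptotic formula for the number of $n\leq x$ with $R_2(n)=2$, and the order of magnitude of the number with $R_2(n)=r$ for each $r\geq3$. The first settles a conjecture of Sabuncu, with a corrected constant, and the second agrees with his prediction. For sums of a square and a prime square we determine the power of $\log\log x$ left open by Granville, Sabuncu and Sedunova. The proofs split off a common Gaussian factor of the representations, and then use sieve methods and the Gowers uniformity of the primes.
\end{abstract}

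\maketitle

\section{Introduction}

Let $r_0(n)$ be the number of representations of $n$ as a sum of two squares. Because $r_0/4$ is multiplicative, classical methods give
\begin{equation}\label{1.1}
\sum_{n\leq x}r_0(n)^k\sim a_kx(\log x)^{2^{k-1}-1}
\end{equation}
for each fixed positive integer $k$ (see \cite{BG}). Multiplicativity is lost once one or both squares are required to be squares of primes. With $p,q$ prime, put
\begin{align*}
R_1(n)&=\#\{(a,p): a\geq1,\ a^2+p^2=n\},\\
R_2(n)&=\#\{(p,q): p\leq q,\ p^2+q^2=n\}.
\end{align*}
For $t=1,2$, the prime number theorem yields
\begin{equation}\label{1.2}
\sum_{n\leq x}R_t(n)=\frac{\pi}{2}\frac{x}{(\log x)^t}+O\Big(\frac{x}{(\log x)^{t+1}}\Big).
\end{equation}
The higher moments are linear combinations of the sums $\sum_{n\leq x}\binom{R_t(n)}{k}$. Each of the $tk$ relevant coordinates is prime with probability of order $1/\log x$, so \eqref{1.1} suggests that such a sum has order $x(\log x)^{2^{k-1}-tk-1}$.

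For $t=1$ and $k=2$, Daniel \cite{Dan} proved that the sum is asymptotic to $\frac98x/\log x$. For $t=2$, upper bounds were given by Erd\H{o}s \cite{Erd} and Rieger \cite{Rie} when $k=2$, and by Blomer and Br\"udern \cite{BB} when $k=3$. They show that the second and third moments of $R_2$ are dominated by diagonal solutions. This fails from the fourth moment on. Sabuncu \cite{Sab} proved upper bounds of the expected order for $k\geq5$, and lower bounds for all $k\geq2$ under a uniform conjecture of Green--Tao type. Recently Gou \cite{Gou} obtained the expected upper bound for every $k$, and showed unconditionally that
$$
\sum_{n\leq x}R_2(n)^k\asymp x(\log x)^{2^{k-1}-2k-1}\qquad(k\geq4).
$$
To our knowledge, Daniel's is the only asymptotic formula known for any of the binomial sums with $k\geq2$. Our first result evaluates all of them. Let $\chi$ be the nonprincipal character modulo $4$.

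\begin{theorem}\label{th1}
Let $t\in\{1,2\}$ and $k\geq2$ be fixed. Then
$$
\sum_{n\leq x}\binom{R_t(n)}{k}\sim c_{t,k}\,x(\log x)^{2^{k-1}-tk-1},
$$
where
$$
c_{t,k}=\frac{2^k}{k!\,(2^{k-1}-1)!}\prod_p\Big(1-\frac1p\Big)^{2^{k-1}}A_p>0.
$$
The primes are taken in increasing order, $A_2=(2-t)^k+2^{tk-1}$, and for odd $p$
$$
A_p=\Big(\frac{p}{p-1}\Big)^{tk}\bigg(\frac12+\frac12\Big(1-\frac{2t}{p-\chi(p)}\Big)^k+\frac{2^{k-1}(1+\chi(p))}{p-1}\bigg).
$$
\end{theorem}

Expanding powers in binomial coefficients, we get
$$
\sum_{n\leq x}R_t(n)^k\sim k!\,c_{t,k}\,x(\log x)^{2^{k-1}-tk-1}\qquad(k\geq t+2).
$$
A short computation gives $c_{1,2}=9/8$, which is Daniel's constant, and
$$
c_{2,2}=\frac{\pi^2}{4}\prod_{p>2}\Big(1+\frac{6+2\chi(p)}{(p-1)^2}\Big)\approx10.0.
$$
Thus $p_1^2+p_2^2=p_3^2+p_4^2\leq x$ has $(8c_{2,2}+o(1))x/(\log x)^3$ solutions in primes with $\{p_1,p_2\}\neq\{p_3,p_4\}$.

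Next we consider the multiplicities
$$
N_t(x;r)=\#\{n\leq x: R_t(n)=r\}.
$$
Let $\delta=1-(1+\log\log2)/\log2=0.08607\ldots$ be the multiplication table constant, and set
$$
E_1(x)=\frac{x}{(\log x)^{1+\delta}\sqrt{\log\log x}},\qquad
E_2(x)=\frac{x}{(\log x)^{3+2\delta}\sqrt{\log\log x}}.
$$
Sabuncu \cite{Sab} conjectured that $N_2(x;2)$ is asymptotic to a constant times $x/(\log x)^3$. For $r\geq3$ he conjectured that $N_2(x;r)$ is asymptotic to $E_2(x)$ times a positive periodic function of $\log\log x$. Granville, Sabuncu and Sedunova \cite{GSS} made the corresponding conjecture for $N_1(x;r)$, $r\geq2$, with $E_1(x)$ in place of $E_2(x)$. They proved that $N_1(x;2)=E_1(x)(\log\log x)^{O(1)}$, and remarked that finding the correct power of $\log\log x$ should require new ideas.

\begin{theorem}\label{th2}
\textup{(i)} We have $N_2(x;2)\sim c_{2,2}\,x/(\log x)^3$.

\textup{(ii)} For each fixed $r\geq3$, we have $N_2(x;r)\asymp E_2(x)$.

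\textup{(iii)} For each fixed $r\geq2$, we have $N_1(x;r)\asymp E_1(x)$. Moreover,
$$
\frac{\pi x}{2\log x}-\#\{n\leq x: R_1(n)\geq1\}\asymp\frac{\pi x}{2\log x}-N_1(x;1)\asymp E_1(x).
$$
\end{theorem}

In particular, $R_1$ and $R_2$ take every positive integer value infinitely often. The constant in (i) differs from the value $0.0282\ldots$ proposed in \cite{Sab}, where the heuristic does not include local corrections to the probability of being prime. In (ii) and (iii) we determine the order of magnitude only; the asymptotic formulae with periodic factors remain open.

Our upper bounds extract the largest Gaussian prime factor, as in \cite{Sab,GSS,Gou}. The scheme of splitting off common factors, sieving in one long variable and averaging the singular series was also used by Fan and Pomerance \cite{FP} and Gabdullin \cite{Gab} for the shifted prime divisor function. To obtain asymptotics, we control bilinear sums over $\Z[i]$ by Gowers norms. This idea is due to Green and Sawhney \cite{GS}, who used it to count primes of the form $p^2+nq^2$; see also \cite{AW}. We apply it to several representations of the same integer at once.

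We fix notation and sketch the argument in Section \ref{sec2}. Section \ref{sec3} compares the primes with their Cram\'er model, and Section \ref{sec4} contains the sieve estimates. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{sec5} and \ref{sec6}.

\section{Outline and notation}\label{sec2}

Fix $t\in\{1,2\}$ and write $R=R_t$. Throughout, $x$ is large and
$$
X=\sqrt x,\quad L=\log\log x,\quad Q=\exp\big((\log X)^{1/10}\big),\quad Y_0=\exp\big(\sqrt{\log x}\big).
$$
The letters $p,q$ are reserved for primes. We write $\tau$ for the divisor function, $P(n)$ for the largest prime factor of $n$ (with $P(1)=1$), and $\nu(n)$ for the number of distinct odd prime factors of $n$. Implied constants may be ineffective. They may depend on $k$ and on other fixed parameters, but dependence on the parameter $w$ below is always displayed. A quantity is \emph{negligible} if it is $O_A(x(\log x)^{-A})$ for every $A$. If $f\geq0$ is multiplicative and bounded on prime powers, then
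\begin{equation}\label{2.1}
\sum_{n\leq x}f(n)\ll\frac{x}{\log x}\exp\Big(\sum_{p\leq x}\frac{f(p)}p\Big);
\end{equation}
see \cite[Chapter III.3]{Ten}.

For $z\in\Z[i]$ let $Nz=|z|^2$, and call $z$ \emph{primitive} if $\gcd(\Re z,\Im z)=1$. The set $\cN$ of norms of primitive elements consists of the positive integers divisible neither by $4$ nor by a prime $p\equiv3\pmod4$. Put $\rho(n)=2^{\nu(n)}1_{\cN}(n)$, so that there are $4\rho(n)$ primitive elements of norm $n$. The letter $\varpi$ denotes a Gaussian integer whose norm is a prime $q\equiv1\pmod4$. In sums, all eight $\varpi$ of norm $q$ are counted.

Call $n\leq x$ \emph{regular} if
\begin{itemize}
\item $P(n)>Y_0$ and $P(n)^2\nmid n$;
\item $|a|,|b|>X/Y_0$ whenever $n=a^2+b^2$;
\item $n$ is not of the form $p^2+(ap)^2$.
\end{itemize}
The standard bound for smooth numbers \cite[Chapter III.5]{Ten} and trivial counting show that only $O(xY_0^{-1/2})$ integers $n\leq x$ are irregular. By Cauchy--Schwarz, they contribute negligibly to any sum whose terms are $\ll(\tau(n)\log x)^{O(1)}$. We shall insert or remove them freely.

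For $a\in\Z$, let $\Lambda_\infty(a)=\log|a|$ if $|a|$ is prime and $\Lambda_\infty(a)=0$ otherwise. For $y\geq2$ let
$$
\Lambda_y(a)=\prod_{p\leq y}\frac{p}{p-1}1_{p\nmid a}.
$$
In both cases put
$$
F_y(z)=\prod_{0\leq e<t}\Lambda_y(\Re i^ez).
$$
A \emph{level} is an element $y$ of $[2,Q]\cup\{\infty\}$.

Two primitive elements are \emph{equivalent} if one is obtained from the other by multiplying by a $2t$-th root of unity and possibly conjugating. For norms exceeding $2$, each class has $4t$ elements, and $F_y$ is constant on classes. Let $\cT_k(n)$ be the set of $k$-tuples of pairwise inequivalent primitive elements of norm $n$. For a vector of levels $\by=(y_1,\ldots,y_k)$, set
$$
T_{\by}(n)=\sum_{\bz\in\cT_k(n)}\prod_{j=1}^kF_{y_j}(z_j).
$$
We write $T^{(k)}_y$ when all $y_j$ equal $y$. Uniformly for regular $n$,
\begin{equation}\label{2.2}
T^{(k)}_\infty(n)=(1+o(1))(4t)^k(\log X)^{tk}\,k!\binom{R(n)}k.
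\end{equation}
For $n\in\cN$, let $G_y(n)=T^{(1)}_y(n)/(4\rho(n))$ be the average of $F_y$ over the primitive elements of norm $n$. Put $\|F_y\|=\max_{Nz\leq x}F_y(z)$. Choosing the entries of a tuple one at a time, we see that, for $n\leq x$,
\begin{equation}\label{2.3}
\Big(G_y(n)-\frac{tk\|F_y\|}{\rho(n)}\Big)_+^k\leq\frac{T^{(k)}_y(n)}{(4\rho(n))^k}\leq G_y(n)^k.
\end{equation}

Let $\cC_k(m)$ be the set of $k$-tuples of primitive elements of norm $m$, no two of which differ by a factor that is a $2t$-th root of unity. For primitive $z_1,z_2$ of norm $n$, let $d(z_1,z_2)$ be the product of the odd prime powers $q^a\|n$ such that $z_1$ and $z_2$ are divisible by different prime ideals above $q$. Then $d(z_1,z_2)d(z_1,\bar z_2)$ is the odd part of $n$. We use two ways of splitting off a common factor.

\begin{lem}\label{lem2.1}
\textup{(i)} Let $n=mq\in\cN$, with $q\equiv1\pmod4$ and $q\nmid m$. If $\Phi$ is invariant under conjugation of each entry, then
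$$
\sum_{\bz\in\cT_k(n)}\Phi(\bz)=2^{k-3}\sum_{N\varpi=q}\ \sum_{\bc\in\cC_k(m)}\Phi(c_1\varpi,\ldots,c_k\varpi).
$$

\textup{(ii)} Let $u,v$ be primitive with coprime norms and $Nv$ odd, and let $\zeta^4=1$. Then $(z_1,z_2)=(uv,\zeta u\bar v)$ is a pair of primitive elements of equal norm, and $d(z_1,z_2)=Nv$. Every pair of primitive elements of equal norm arises from exactly four triples $(u,v,\zeta)$.
\end{lem}

\begin{proof}
A primitive element whose norm is divisible by $q=N\varpi$ is divisible by exactly one of $\varpi,\bar\varpi$. Hence conjugating entries gives a $2^k$-to-one map from $\cT_k(n)$ onto the tuples $\varpi\bc$ with $\bc\in\cC_k(m)$. Averaging over $\varpi$ gives (i). In (ii), unique factorization determines $v$ up to a unit as the part of $z_1$ lying above $d(z_1,z_2)$. Then $v$ determines $u$ and $\zeta$.
\end{proof}

We describe the argument for $t=2$. By Lemma \ref{lem2.1}(ii) with $u=a+bi$ and $v=c+di$, counting pairs of representations amounts to making the absolute values of
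$$
ac-bd,\quad ad+bc,\quad ac+bd,\quad bc-ad
$$
prime. After conjugating $z_2$ if necessary, $u$ is the longer variable. Then these are linear forms in $u$ whose coefficients are smaller than the range of $u$. We show that, on average over $v$, the weight $\Lambda_\infty$ may be replaced by $\Lambda_Q$, even when $u$ and $v$ carry arbitrary weights. A sieve in the largest prime factor of $n$ then lowers the level from $Q$ to a large constant $w$. This proves Theorem \ref{th1} for $k=2$.

Three or more representations need not share a factor of norm exceeding $\sqrt x$, so this argument does not apply to them directly. However, for $k\geq3$ the sum in Theorem \ref{th1} comes from integers for which $\rho(n)$ is much larger than $(\log x)^2$. The result for pairs, taken with the weight $\rho(n)^{k-2}$, shows that $G_\infty(n)$ is close to $G_w(n)$ for most of these integers, and this suffices.

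Theorem \ref{th2}(ii) is governed instead by the integers with $\rho(n)\asymp(\log x)^2$. Here a lower bound of the right order is enough. We may therefore restrict to $n$ with a prime factor exceeding $\sqrt x$, and this factor is shared by all the representations.

\section{The comparison with the Cram\'er model}\label{sec3}

In this section we prove the following estimate.

\begin{prop}\label{prop3.1}
Fix $J\geq1$ and $\e,B>0$. For $x^\e\leq m\leq x^{1/2-\e}$, let $\bb$ run over the $J$-tuples of primitive elements of norm $m$ that are pairwise linearly independent over $\mathbb R$. Suppose that $|\alpha(u)|\leq\tau(Nu)^B$ and $|\beta(\bb)|\leq\tau(m)^B$. Let $f_1=\Lambda_\infty-\Lambda_Q$, and let each of $f_2,\ldots,f_J$ be $\Lambda_y$ for some level $y$. Then
$$
\sum_m\sum_{\bb}\beta(\bb)\sum_{0<Nu\leq x/m}\alpha(u)\prod_{j=1}^Jf_j(\Re b_ju)
$$
is negligible, uniformly in $\alpha$, $\beta$ and the levels.
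\end{prop}

By telescoping, in a sum of this shape with factors $\Lambda_{y_j}$ we may replace every $\Lambda_\infty$ by $\Lambda_Q$ with a negligible error.

Let $V=\lceil4X\rceil$. For a probability measure $\mu$ on $\Z/V\Z$, let $\mu^\circ$ be the law of the difference of two independent samples. For a list $\sA=(\mu_1,\ldots,\mu_s)$ with $s\geq1$, we write $h\sim\sA$ if $h_1,\ldots,h_s$ are independent with laws $\mu_1^\circ,\ldots,\mu_s^\circ$. For $f\colon\Z/V\Z\to[-1,1]$, put
$$
\partial_hf(a)=\prod_{\omega\in\{0,1\}^s}f(a+\omega\cdot h),\qquad [f]_{\sA}=\E_a\E_{h\sim\sA}\,\partial_hf(a)\in[0,1].
$$
Let $\upsilon^s$ be the list of $s$ copies of the uniform measure $\upsilon$. Then $[f]_{\upsilon^s}=\|f\|_{U^s}^{2^s}$, where $\|\cdot\|_{U^s}$ is the Gowers norm. The order of a list is irrelevant, and
\begin{equation}\label{3.1}
[f]_{\sA,\sB}=\E_{h\sim\sB}[\partial_hf]_{\sA},\qquad [f]_{\sA}^2\leq[f]_{\sA,\mu}.
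\end{equation}
For functions $f_\omega$ with values in $[-1,1]$, the Gowers--Cauchy--Schwarz inequality gives
\begin{equation}\label{3.2}
\Big|\E_a\E_{h\sim\sA}\prod_\omega f_\omega(a+\omega\cdot h)\Big|^{2^s}\leq[f_0]_{\sA}.
\end{equation}

The arithmetic input is the following theorem.

\begin{theorem}[Leng]\label{th3.2}
Let $f$ be the restriction of $\Lambda_\infty-\Lambda_Q$ to $[-X,X]$, viewed as a function on $\Z/V\Z$. Then $\|f\|_{U^s}\ll_{s,A}(\log x)^{-A}$ for all $s$ and $A$.
\end{theorem}

\begin{proof}
For the von Mangoldt function $\Lambda$ and our choice of $Q$, the ineffective bound $\|\Lambda-\Lambda_Q\|_{U^s[X]}\ll_{s,A}(\log X)^{-A}$ is due to Leng \cite[Section 5]{Leng}, building on \cite{LSS,TT}. It is used in this form in \cite{GS}. Proper prime powers change the norm by $O(X^{-c})$ for some $c=c(s)>0$. The two halves of $[-X,X]$ are combined by the triangle inequality.
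\end{proof}

The next two lemmas form a concatenation theorem. Such theorems originate with Tao and Ziegler \cite{TZ}. Lemma \ref{lem3.3} is a version of the basic inequality of Kuca \cite{Kuc} and Kravitz, Kuca and Leng \cite{KKL}, and we include its short proof. All functions in these lemmas take values in $[-1,1]$, and all random lists take finitely many values.

\begin{lem}\label{lem3.3}
Let $(\sA,\mu)$ be a random list, where $\sA$ has fixed length $s\geq1$, and let $(\sA',\mu')$ be an independent copy. Then
$$
\big(\E[f]_{\sA,\mu}\big)^{2^{2s+1}}\leq\E[f]_{\sA,\sA',\mu*\mu'}.
$$
\end{lem}

\begin{proof}
Let $\langle\phi,g\rangle=\E_a\phi(a)g(a)$ and
$$
\cD g(a)=\E_{y\sim(\sA,\mu)}\prod_{\omega\in\{0,1\}^{s+1}\setminus\{0\}}g(a+\omega\cdot y).
$$
Define $\cD'$ in the same way from $(\sA',\mu')$. Fixing the last coordinate $r$ of $y$ and applying \eqref{3.2}, we get
\begin{equation}\label{3.3}
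|\langle\phi,\cD g\rangle|^{2^s}\leq\E_{r\sim\mu^\circ}[\phi\cdot g(\cdot+r)]_{\sA}.
\end{equation}
Since $[f]_{\sA,\mu}=\langle f,\cD f\rangle$, Cauchy--Schwarz gives $(\E[f]_{\sA,\mu})^2\leq\E\langle\cD'f,\cD f\rangle$.

Write $\cD'f=\E_{y\sim(\sA',\mu')}\phi_y$, where $\phi_y(a)=\prod_{\omega\neq0}f(a+\omega\cdot y)$. Then $\E_y\partial_h\phi_y=\cD'(\partial_hf)$. By \eqref{3.3} and Jensen's inequality,
$$
|\langle\cD'f,\cD f\rangle|^{2^s}\leq\E_y\E_r[\phi_y\cdot f(\cdot+r)]_{\sA}=\E_r\E_{h\sim\sA}\big\langle\partial_hf(\cdot+r),\cD'(\partial_hf)\big\rangle.
$$
By \eqref{3.3} for $\cD'$, the $2^s$-th power of the right side is at most
$$
\E_{r\sim\mu^\circ}\E_{r'\sim\mu'^\circ}\E_{h\sim\sA}\big[\partial_hf(\cdot+r)\,\partial_hf(\cdot+r')\big]_{\sA'}.
$$
This equals $[f]_{\sA,\sA',\mu*\mu'}$, because $r'-r$ has law $(\mu*\mu')^\circ$. Averaging over the lists completes the proof.
\end{proof}

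Put $\hat\mu(\xi)=\sum_a\mu(a)e^{-2\pi ia\xi/V}$ for measures and $\hat g(\xi)=\E_ag(a)e^{-2\pi ia\xi/V}$ for functions.

\begin{lem}\label{lem3.4}
Let $s\geq1$, and let $l$ be a power of two. There are $s'$ and $C$, depending only on $s$ and $l$, with the following property. If a random list $(\mu_1,\ldots,\mu_s)$ satisfies
$$
\sum_{\xi\in\Z/V\Z}\big(\E|\hat\mu_j(\xi)|^2\big)^l\leq\kappa\qquad(1\leq j\leq s),
$$
then $\big(\E[f]_{\mu_1,\ldots,\mu_s}\big)^C\leq\kappa^C[f]_{\upsilon^{s'}}$ for every $f$.
\end{lem}

\begin{proof}
Note that $\kappa\geq1$. We induct on $s$. Let $\sA=(\mu_1,\ldots,\mu_{s-1},\upsilon)$. By \eqref{3.1} and $\log l/\log2$ applications of Lemma \ref{lem3.3}, a bounded power of $\E[f]_{\mu_1,\ldots,\mu_s}$ is at most $\E[f]_{\sB,\mu}$, where
$$
\sB=(\sA^{(1)},\ldots,\sA^{(l)}),\qquad \mu=\mu_s^{(1)}*\cdots*\mu_s^{(l)},
$$
and the superscripts indicate independent copies. For any $g$,
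$$
[g]_\mu=\sum_\xi|\hat g(\xi)|^2|\hat\mu(\xi)|^2\leq[g]_{\upsilon^2}^{1/2}\Big(\sum_\xi|\hat\mu(\xi)|^2\Big)^{1/2}.
$$
By independence, $\E\sum_\xi|\hat\mu(\xi)|^2\leq\kappa$. Taking $g=\partial_hf$ and using Cauchy--Schwarz, we obtain
$$
(\E[f]_{\sB,\mu})^2\leq\kappa\,\E[f]_{\sB,\upsilon^2}.
$$
For $s=1$ we are done. For $s>1$, fix all measures in $(\sB,\upsilon^2)$ other than $\mu_1^{(1)},\ldots,\mu_{s-1}^{(1)}$, and let $h$ be drawn from the list of fixed measures. Apply the induction hypothesis to $\partial_hf$ and use Jensen's inequality. This replaces $\mu_1^{(1)},\ldots,\mu_{s-1}^{(1)}$ by uniform measures, at the cost of a bounded power and a factor $\kappa^{O(1)}$. Doing the same for the other $l-1$ copies proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3.1}]
Let $\cL=(\log x)^A$, where $A\geq1$ is arbitrary. Exponents $O(1)$ below do not depend on $A$. The terms with $\tau(m)>\cL$ contribute $\ll x(\log x)^{O(1)}/\cL$, and we discard them. Each remaining $m$ gives at most $\cL^{O(1)}$ tuples $\bb$. Let $\Sigma$ be the part of the sum with $M<m\leq2M$, where $x^\e/2\leq M\leq x^{1/2-\e}$, and put $U=x/M$. Let $\eta=\cL^{-C}$ with $C$ fixed. It suffices to prove that
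\begin{equation}\label{3.4}
|\Sigma|^2\ll\eta x^2\cL^{O(1)},
\end{equation}
with the exponent $O(1)$ independent of $C$.

We restrict each $f_j$ to $[-X,X]$ and divide it by a constant multiple of $\log x$, so that $|f_j|\leq1$. Cauchy--Schwarz in $u$ gives
$$
|\Sigma|^2\ll U\cL^{O(1)}\sum_{\bb,\bb'}|I(\bb,\bb')|,\qquad I(\bb,\bb')=\sum_{u\in\Omega}\prod_{j=1}^{2J}f_j(\Re b_ju).
$$
Here $b_{J+j}=b'_j$, $f_{J+j}=f_j$, and $\Omega$ is the set of lattice points with $Nu\leq x/\max(m,m')$. Clearly $I\ll U$. There are at most $M\cL^{O(1)}\leq\eta M^2$ pairs with $m=m'$, and their contribution is acceptable. Let $\mathcal I$ be the set of the other pairs. We may assume that $\eta M^2\leq|\mathcal I|\leq M^2\cL^{O(1)}$.

Fix a pair in $\mathcal I$. Two proportional primitive elements agree up to sign, so the numbers
$$
\Delta_j=\Im(\bar b_1b_j)=\Re(b_1\cdot i\bar b_j)\qquad(2\leq j\leq2J)
$$
satisfy $0<|\Delta_j|\leq2M$. Put $s=2J-1$ and $H=\lfloor\eta X/M\rfloor\geq\eta x^\e/2$. For $1\leq h_j\leq H$, the shift $\sum_{j\geq2}h_ji\bar b_j$ has modulus $O(\eta\sqrt U)$. Adding it to $u$ therefore changes $I$ by $O(\eta U)$.

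Average over the $h_j$. For $j\geq2$, the $j$-th factor does not depend on $h_j$, while the first factor is $f_1(\Re b_1u+\sum_j\Delta_jh_j)$. By $s$ applications of Cauchy--Schwarz, the $2^s$-th power of the average for a fixed $u$ is at most $\Psi(\Re b_1u)$, where
$$
\Psi(a)=\E_{h^0,h^1\in\{1,\ldots,H\}^s}\prod_{\omega\in\{0,1\}^s}f_1\Big(a+\sum_j\Delta_jh_j^{\omega_j}\Big)\geq0.
$$
Since $b_1$ is primitive, $\Re b_1u$ takes each value $O(\sqrt{U/M})=O(U/X)$ times on $\Omega$. Let $\mu_j$ be the law of $\Delta_jh$ modulo $V$, with $h$ uniform on $\{1,\ldots,H\}$. As $2sMH<X$, there is no wraparound, and $\sum_{a\in\Z}\Psi(a)=V[f_1]_{\mu_2,\ldots,\mu_{2J}}$. H\"older's inequality now gives
\begin{equation}\label{3.5}
\E|I|\ll\eta U+U\big(\E[f_1]_{\mu_2,\ldots,\mu_{2J}}\big)^{2^{-s}},
\end{equation}
where $\E$ is the average over $\mathcal I$.

To check the hypothesis of Lemma \ref{lem3.4}, we first show that, for $d\neq0$,
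\begin{equation}\label{3.6}
\#\{(\bb,\bb')\in\mathcal I:\Delta_j=d\}\ll\tau(|d|)^2M\cL^{O(1)}.
\end{equation}
If $j\leq J$, write $\bar b_1b_j=a+id$. Then $(m-a)(m+a)=d^2$, so there are at most $\tau(d^2)\leq\tau(|d|)^2$ choices of $m$. If $j>J$, fix $\bb$. The solutions $b_j$ of $\Im(\bar b_1b_j)=d$ differ by integer multiples of $b_1$, so $O(1)$ of them have norm at most $2M$. In both cases \eqref{3.6} follows.

We have $\E|\hat\mu_j|^2=\hat\sigma$, where $\sigma$ is the law of $\Delta_j(h-h')$ when the pair in $\mathcal I$ is also random. This law is supported in $[-X,X]$, and $\sigma(0)=1/H$. By \eqref{3.6}, for $a\neq0$,
$$
\sigma(a)\ll\frac{\tau(|a|)^3\cL^{O(1)}}{\eta MH}\ll\frac{\tau(|a|)^3\cL^{O(1)}}{\eta^2X}.
$$
Let $l\geq\max(2,1/\e)$ be a power of two. Separating the mass at $0$ and applying Parseval's identity to the rest, we obtain
$$
\sum_\xi\hat\sigma(\xi)^l\ll VH^{-l}+V\sum_{a\neq0}\sigma(a)^2\ll\eta^{-4}\cL^{O(1)}.
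$$
This is a fixed power of $\log x$. By Lemma \ref{lem3.4} and Theorem \ref{th3.2}, the right side of \eqref{3.5} is $O(\eta U)$. This proves \eqref{3.4}.
\end{proof}

\section{The upper bound}\label{sec4}

For squarefree $d$, let $\Gamma_d=(\Z[i]/d)^*/(\Z/d)^*=\prod_{p|d}\Gamma_p$. The group $\Gamma_p$ is cyclic of even order $p-\chi(p)$. In it, $i$ has order $2$ and $\bar\gamma=\gamma^{-1}$. For odd $p$, its only real nontrivial character is $\gamma\mapsto(\frac{N\gamma}{p})$. Let $\pi^*(Y)\sim4Y/\log Y$ be the number of $\varpi$ with $N\varpi\leq Y$, and let $\pi^*(Y;d,\gamma)$ count those in the class $\gamma\in\Gamma_d$. Put $D_0=\exp((\log x)^{1/5})$.

\begin{lem}\label{lem4.1}
For fixed $A,B$, uniformly for $Y_0\leq Y\leq x$,
$$
\sum_{\substack{d\leq D_0\\ d\ \textup{squarefree}}}\tau(d)^B\max_{\gamma\in\Gamma_d}\Big|\pi^*(Y;d,\gamma)-\frac{\pi^*(Y)}{|\Gamma_d|}\Big|\ll\frac{Y}{(\log x)^A}.
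$$
\end{lem}

\begin{proof}
The maximum is at most $|\Gamma_d|^{-1}\sum_{\psi\neq1}|S(\psi)|+O(\log2d)$, where $\psi$ runs over characters of $\Gamma_d$ and $S(\psi)=\sum_{N\varpi\leq Y}\psi(\varpi)$. If $\psi(i)=-1$, then $S(\psi)=0$. Otherwise $\psi$ is a ray class character of $\mathbb Q(i)$ modulo $d$, and $d\leq\exp(\sqrt{\log Y})$.

If such a $\psi$ is not real, its $L$-function has no exceptional zero. The prime ideal theorem then gives $S(\psi)\ll Y\exp(-c\sqrt{\log Y})$; see \cite[Theorems 5.13 and 5.35]{IK}. Since $\sqrt{\log Y}\geq(\log x)^{1/4}$, these characters contribute an acceptable amount.

If $\psi$ is real and $\psi(i)=1$, then $\psi(\gamma)=(\frac{N\gamma}{e})$ for some odd $e\mid d$ with $e>1$. Hence $S(\psi)\ll\varphi(e)E(e)+\log d$, where
$$
E(e)=\max_{(a,4e)=1}\Big|\pi(Y;4e,a)-\frac{\operatorname{li}Y}{\varphi(4e)}\Big|.
$$
As $|\Gamma_d|\geq\varphi(d)$, the terms $\varphi(e)E(e)$ contribute $\ll(\log x)^{O(1)}\sum_{e\leq D_0}\tau(e)^BE(e)$. The Bombieri--Vinogradov theorem, in its standard form with divisor weights, completes the proof.
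\end{proof}

Fix $k\geq1$ and put $J=tk$. For $\bc\in\cC_k(m)$, let $b_1,\ldots,b_J$ be the numbers $i^ec_j$ with $0\leq e<t$ and $1\leq j\leq k$. They are pairwise linearly independent over $\mathbb R$. For $m<x$, define
$$
\Delta=2m\prod_{j<l}|\Im(\bar b_jb_l)|,\qquad D=\prod_{p|\Delta}\Big(1+\frac1p\Big),
$$
$$
s_w=\sum_{\substack{p|\Delta\\p>w}}\frac1p,\qquad \ell=\frac{\log x}{\log(x/m)}.
$$
Since $0<\Delta\leq x^{O(1)}$, we have $D\ll L$, and the primes $p>\log x$ contribute $O(1/L)$ to $\sum_{p|\Delta}1/p$. Each congruence $\Re b_j\gamma\equiv0\pmod p$ defines a line in $\Z[i]/p$. If $p\nmid\Delta$, these lines are distinct and their nonzero elements are units.

Let $\sum^{(K)}$ denote summation over $m\in\cN$ with $\nu(m)=K$ and $m\max(P(m),Y_0)\leq x$, and over $\bc\in\cC_k(m)$. Put
$$
Z=2^{k-1}L+C_0,\qquad h_K=Z^K/K!,
$$
where $C_0=C_0(k)$ is a large constant. The next lemma plays the role of the singular series averages in \cite{Sab} and \cite[Lemma 4.1]{Gab}. We need it with the number of prime factors prescribed, since otherwise a power of $L$ would be lost in Theorem \ref{th2}.

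\begin{lem}\label{lem4.2}
For fixed $A>0$, uniformly in $K\geq0$ and $w\geq2$,
\begin{align}
\sumK\frac{(\ell D)^A}{m}&\ll h_K\big(1+L^A(0.9)^K\big),\label{4.1}\\
\sumK\frac{\min(1,s_w)}{m}&\ll h_K\Big(\frac1w+\frac1L+(0.9)^K\Big).\label{4.2}
\end{align}
\end{lem}

\begin{proof}
Up to units and a possible common factor $1+i$, the tuple $\bc$ is the coordinatewise product of $K$ \emph{blocks} $(\varpi_1^a,\ldots,\varpi_k^a)$. Within a block, the $\varpi_j$ have the same norm $q\leq x$ and are taken up to units. Give this block the weight $q^{-a}$. The total weight of all blocks is $Z_0=2^{k-1}L+O(1)$, and we may assume that $Z\geq Z_0+1$. In particular, $\sum^{(K)}1/m\ll Z_0^K/K!\leq h_K$.

Suppose that $2^j\leq\ell<2^{j+1}$ with $j\geq1$, and put $y=x^{2^{-j}}$. Then $m\geq\sqrt x$ and $\max(P(m),Y_0)\leq y$. With $\theta=1/\log y$ we have $m^{-1}\leq e^{-2^{j-1}}m^{\theta-1}$. The blocks with $q\leq y$, weighted by $q^{a(\theta-1)}$, have total weight at most $Z$ if $C_0$ is large. Summing over $j$ gives
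\begin{equation}\label{4.3}
\sumK\frac{\ell^{2A}}m\ll h_K.
\end{equation}

Now choose $K$ blocks independently, with probabilities proportional to their weights. The sum of $1/m$ over the tuples whose blocks have a given property is $O(Z_0^K/K!)$ times the probability of that property. Say that a block \emph{separates} the indices $j\neq l$ if $a=1$, $q>Y_0$, and $\varpi_j,\varpi_l$ are not associates. This has probability $1/4+o(1)$. Call $\bc$ \emph{exceptional} if some pair of indices is separated by none of its blocks. Then
\begin{equation}\label{4.4}
\sumK\frac{1_{\bc\text{ exceptional}}}{m}\ll h_K(0.8)^K.
\end{equation}

Let $p\leq\log x$ be an odd prime dividing $\Delta$. Then either $p\mid m$, or $p\nmid m$ and $c_j/c_l\in\{1,i\}$ in $\Gamma_p$ for some $j\neq l$. The first event has probability $O(K/(pL))$. For the second, with $\bc$ not exceptional, condition on which blocks separate $j$ and $l$, and fix all blocks except the first of these. Up to a unit, $c_j/c_l=\gamma\varpi^2$ in $\Gamma_p$. Here $\gamma$ is fixed, and $\varpi$ is drawn from $Y_0<N\varpi\leq x$ with probability proportional to $1/N\varpi$. So $\varpi$ must lie in one of at most four classes of $\Gamma_p$. By Lemma \ref{lem4.1} and partial summation, this has probability $O(1/p)$. Since $(1+K/L)Z_0^K\ll Z^K$, we obtain
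\begin{equation}\label{4.5}
\sumK\frac{1_{p|\Delta}\,1_{\bc\text{ not exceptional}}}{m}\ll\frac{h_K}p\qquad(p\leq\log x),
\end{equation}
the case $p=2$ being trivial. The estimates \eqref{4.4} and \eqref{4.5} give \eqref{4.2}.

Finally, let $\xi=2+\sum_{p|\Delta,\,p\leq\log x}p^{-1/2}$. The primes $p>\xi^2$ contribute $O(1)$ to $\sum_{p|\Delta}1/p$. Thus $D\ll\log\xi$, and so $D^{2A}\ll\xi$. Using \eqref{4.5} for the non-exceptional tuples and $D\ll L$ for the others, we find that
$$
\sumK\frac{D^{2A}}m\ll h_K\big(1+L^{2A}(0.8)^K\big).
$$
Together with \eqref{4.3} and Cauchy--Schwarz, this proves \eqref{4.1}.
\end{proof}

Write $F_y=\prod_{p\leq y}F^{(p)}$ for finite $y$, where
$$
F^{(p)}(z)=\prod_{0\leq e<t}\frac p{p-1}1_{p\nmid\Re i^ez}.
$$
For finite levels $y_1,\ldots,y_k$, define
$$
\fS_{\by}(\bc)=\prod_p\beta_p,\qquad \beta_p=\frac1{|\Gamma_p|}\sum_{\gamma\in\Gamma_p}\ \prod_{j:\,y_j\geq p}F^{(p)}(c_j\gamma).
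$$
The description of the lines given above shows that
\begin{equation}\label{4.6}
\beta_p=1+O(p^{-1})\ \text{ for all }p,\qquad \beta_p=1+O(p^{-2})\ \text{ for }p\nmid\Delta.
\end{equation}

\begin{lem}\label{lem4.3}
Let $\bc\in\cC_k(m)$ with $m\leq x/Y_0$.

\textup{(i)} If all the levels are finite and $Y_0\leq Y\leq x$, then for every $A$
$$
\sum_{N\varpi\leq Y}\prod_jF_{y_j}(c_j\varpi)=\fS_{\by}(\bc)\pi^*(Y)+O_A\Big(\frac Y{(\log x)^A}\Big).
$$

\textup{(ii)} For arbitrary levels,
$$
\sum_{\varpi:\ mN\varpi\ \textup{regular}}\ \prod_jF_{y_j}(c_j\varpi)\ll\frac{x}{m\log x}(\ell D)^{J+2}.
$$
Both estimates are uniform in $\bc$ and in the levels.
\end{lem}

\begin{proof}
(i) We may discard the $\varpi$ with $N\varpi\leq Q$. The others are to be sifted by at most $J$ classes of $\Gamma_p$ for each $p\leq Q$. If every class is removed for some $p$, then both the sum and $\fS_{\by}(\bc)$ vanish. Otherwise the proportion removed is at most $\min(J/(p-1),p/(p+1))$, so the sieve has uniformly bounded dimension. Apply the fundamental lemma \cite[Lemma 6.3]{IK} with level of distribution $D_0$. Since $\log D_0/\log Q\geq(\log x)^{1/10}$, the relative error in the main term is $O(\exp(-(\log x)^{1/10}))$. The remainder terms are bounded by Lemma \ref{lem4.1}. Multiplying by the normalizing factors, whose product is $O((\log x)^J)$, gives (i).

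(ii) Put $Y=x/m$ and $y_j'=\min(y_j,Y^{1/10})$. By regularity, the coordinates of $c_j\varpi$ exceed $x^{1/10}$ in absolute value. Hence $F_{y_j}(c_j\varpi)\ll\ell^tF_{y'_j}(c_j\varpi)$.

Sift the lattice points $\gamma$ with $N\gamma\leq Y$ by the primes $J+2<p\leq Y^{1/10}$ not dividing $\Delta$. We remove $\gamma$ if $p\mid N\gamma$, or if $p\mid\Re i^ec_j\gamma$ for some $e<t$ and some $j$ with $y_j'\geq p$. Modulo $p$, this removes the origin and
$$
1+\chi(p)+t\,\#\{j:y'_j\geq p\}
$$
distinct lines. For squarefree $d\leq Y^{1/4}$, the remainder term modulo $d$ is $O(\tau(d)^{O(1)}\sqrt Y)$. The upper bound sieve therefore leaves
$$
\ll D^{J+2}\frac{Y}{\log Y}\prod_j(\log y'_j)^{-t}
$$
points. They include every $\varpi$ with $N\varpi>Y^{1/10}$ that contributes to the sum. The remaining $\varpi$ contribute $O(\ell^JY^{1/10}(\log Y)^J)$. Since $F_{y'_j}\ll(\log y'_j)^t$ and $Y/\log Y=\ell x/(m\log x)$, the claim follows.
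\end{proof}

\begin{prop}\label{prop4.4}
Uniformly in $K\geq1$ and in the levels $y_1,\ldots,y_k$,
\begin{equation}\label{4.7}
\sum_{\substack{n\ \textup{regular}\\ \nu(n)=K}}T_{\by}(n)\ll\frac x{\log x}\,h_{K-1}\big(1+L^{J+2}(0.9)^K\big).
\end{equation}
Consequently, for fixed $\lambda>0$,
\begin{equation}\label{4.8}
\sum_{n\leq x}\lambda^{\nu(n)}T_{\by}(n)\ll x(\log x)^{2^{k-1}\lambda-1}.
\end{equation}
If $2^{k-1}\lambda\geq4$, the terms of \eqref{4.8} with $\nu(n)<3L$ contribute $o\big(x(\log x)^{2^{k-1}\lambda-1}\big)$.
\end{prop}

\begin{proof}
For \eqref{4.7}, apply Lemma \ref{lem2.1}(i) with $q=P(n)$, then Lemma \ref{lem4.3}(ii) and \eqref{4.1}. Summing over $K$ gives \eqref{4.8}, because $\sum_K\lambda^Kh_K=e^{\lambda Z}$ and $L^{J+2}e^{0.9\lambda Z}=o(e^{\lambda Z})$. For the last claim, note that a Poisson variable of mean $\lambda Z\geq4L$ is less than $3L$ with probability $o(1)$.
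\end{proof}

\section{The asymptotic formula}\label{sec5}

In this section $w\geq2$ is held constant as $x\to\infty$. The terms $o(1)$ may depend on $w$. We begin with pairs of representations.

\begin{prop}\label{prop5.1}
Let $\lambda\geq1$ be fixed and let $y_1,y_2\in\{w,\infty\}$. Then
$$
\sum_{n\leq x}\lambda^{\nu(n)}\big(T_{(y_1,y_2)}(n)-T_{(w,w)}(n)\big)\ll\big(w^{-1/2}+o(1)\big)\,x(\log x)^{2\lambda-1}.
$$
\end{prop}

\begin{proof}
We first replace each level $\infty$ by $Q$. Let $0<\e<1/10$. Call a pair $(z_1,z_2)$ \emph{good} if $d(z_1,z_2)$ or $d(z_1,\bar z_2)$ lies in $[x^\e,x^{1/2-\e}]$. If the common norm $n$ is regular, the product of these two numbers exceeds $x/(2Y_0^2)$. So at most one of them lies in this interval, and a good pair automatically belongs to $\cT_2(n)$.

By symmetry and Lemma \ref{lem2.1}(ii), the contribution of the good pairs to $\sum_n\lambda^{\nu(n)}T_{(y_1,y_2)}(n)$ is, up to a negligible error,
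$$
\frac12\sum_{\zeta^4=1}\ \sum_{x^\e\leq Nv\leq x^{1/2-\e}}\ \sum_{\substack{Nu\leq x/Nv\\(Nu,Nv)=1}}\lambda^{\nu(Nu)+\nu(Nv)}F_{y_1}(uv)F_{y_2}(\zeta u\bar v),
$$
where $u,v$ are primitive and $Nv$ is odd. Remove the coprimality condition by M\"obius inversion over the common divisors $g$ of $Nu$ and $Nv$. The terms with $g>(\log x)^A$ have $g^2\mid N(uv)$, and they contribute $\ll x(\log x)^{O(1)-A/2}$. For each smaller $g$, Proposition \ref{prop3.1} applies to the tuple formed by $i^ev$ and $i^e\zeta\bar v$, $0\leq e<t$. These numbers are pairwise independent, because $v$ is primitive of odd norm exceeding $1$. So replacing $\infty$ by $Q$ changes the contribution of the good pairs negligibly.

If a pair of regular norm is not good, then $d(z_1,z_2)$ and $d(z_1,\bar z_2)$ both lie in
$$
I_\e=[1,x^\e)\cup(x^{1/2-\e},x^{1/2+\e})\cup(x^{1-2\e},x].
$$
We bound the contribution of these pairs for arbitrary levels. Apply Lemma \ref{lem2.1}(i) with $q=P(n)$, and note that $d(c_1\varpi,c_2\varpi)=d(c_1,c_2)$. By Lemma \ref{lem4.3}(ii), Cauchy--Schwarz and \eqref{4.1}, the contribution is
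$$
\ll x(\log x)^{\lambda-1}\bigg(\sum_K\lambda^K\sumK\frac{1_{d(c_1,c_2)\in I_\e}}m\bigg)^{1/2}.
$$
By Lemma \ref{lem2.1}(ii), the expression in parentheses is
$$
\ll\sum_{m_1\leq x}\frac{\rho(m_1)\lambda^{\nu(m_1)}}{m_1}\sum_{m_2\in I_\e}\frac{\rho(m_2)\lambda^{\nu(m_2)}}{m_2}\ll(\e+o(1))(\log x)^{2\lambda}.
$$
Here we used partial summation and the bound $\sum_{m\leq M}\rho(m)\lambda^{\nu(m)}\ll M(\log2M)^{\lambda-1}$, which follows from \eqref{2.1}. The implied constants in the last two displays do not depend on $\e$. Letting $\e\to0$, we see that replacing $\infty$ by $Q$ costs $o(x(\log x)^{2\lambda-1})$.

It remains to prove the proposition for $y_1,y_2\in\{w,Q\}$. Apply Lemma \ref{lem2.1}(i) with $q=P(n)$, and then Lemma \ref{lem4.3}(i) with $Y=x/m$ and with $Y=\max(P(m),Y_0)$. Up to a negligible error, the sum to be estimated is
\begin{equation}\label{5.1}
\ll\frac x{\log x}\sum_K\lambda^K\sumK\frac{\ell}{m}\,\big|\fS_{(y_1,y_2)}(\bc)-\fS_{(w,w)}(\bc)\big|.
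\end{equation}
The two singular series have the same factors at the primes $p\leq w$. By \eqref{4.6}, their difference is $\ll D^{O(1)}(1/w+\min(1,s_w))$. Cauchy--Schwarz and Lemma \ref{lem4.2} now show that \eqref{5.1} is $\ll(w^{-1/2}+o(1))x(\log x)^{2\lambda-1}$.
\end{proof}

From now on $k\geq2$ is fixed and $\cM=x(\log x)^{2^{k-1}-1}$.

\begin{lem}\label{lem5.2}
We have $\sum_{n\leq x}T_w^{(k)}(n)=(4^kC_w+o(1))\cM$, where
$$
\lim_{w\to\infty}C_w=\frac1{(2^{k-1}-1)!}\prod_p\Big(1-\frac1p\Big)^{2^{k-1}}A_p>0.
$$
\end{lem}

\begin{proof}
By \eqref{2.3}, $T_w^{(k)}=(4\rho G_w)^k+O_w(\rho^{k-1})$. By \eqref{2.1}, the error term sums to $o(\cM)$.

Let $\Theta=\{i\}$ if $t=1$ and $\Theta=\{1,i\}$ if $t=2$. For primitive $z$, we have $F^{(p)}(z)=0$ if $z$ is a unit modulo $p$ whose class in $\Gamma_p$ lies in $\Theta$. Otherwise $F^{(p)}(z)=(p/(p-1))^t$. Expanding in characters, we write $F_w$ as a linear combination of characters $\psi$ of the groups $\Gamma_d$ with $d\mid\prod_{p\leq w}p$, extended by zero to non-units. So $\rho G_w$ is the same linear combination of the functions
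$$
\theta_\psi(n)=\frac14\sum_{\substack{z\text{ primitive}\\Nz=n}}\psi(z).
$$
If $\psi(i)=-1$, then $\theta_\psi=0$. Otherwise $\theta_\psi$ is multiplicative, $|\theta_\psi|\leq\rho$, and $\theta_\psi(N\varpi)=2\Re\psi(\varpi)$. If $\psi$ is not real, Lemma \ref{lem4.1} shows that $\psi(\varpi)\neq\pm1$ for a positive proportion of $\varpi$. Then \eqref{2.1} gives $\sum_{n\leq x}|\theta_\psi(n)|\rho(n)^{k-1}=o(\cM)$.

We may therefore keep only the real characters with $\psi(i)=1$. This replaces $G_w(n)$ by $\prod_{p\leq w}\sigma_p(n)$, where
$$
\sigma_p(n)=\Big(\frac p{p-1}\Big)^t\bigg(1-\frac t{p-\chi(p)}\Big(1_{p\nmid n}+\Big(\frac np\Big)\Big)\bigg)
$$
and the Legendre symbol is omitted for $p=2$.

For odd $p$, write $\sigma_p(n)^k=\sigma^*_p(n)+\kappa_p(\frac np)$, where $\sigma_p^*(n)$ depends only on whether $p\mid n$. Put $\sigma_2^*=\sigma_2^k$. Multiplying out, we get a linear combination of the sums
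$$
\sum_{n\leq x}\rho(n)^k\Big(\frac ne\Big)\prod_{p\leq w,\ p\nmid e}\sigma_p^*(n),
$$
with $e$ odd and squarefree, and with coefficient $1$ at $e=1$. Let $\chi_e=(\frac{\cdot}e)$. The corresponding Dirichlet series is $(L(s,\chi_e)L(s,\chi_e\chi))^{2^{k-1}}$ times an Euler product that converges absolutely for $\Re s>1/2$. For $e>1$ it has no pole at $s=1$, and the usual contour integration shows that the sum is $o(\cM)$. For $e=1$, the same argument gives $(C_w+o(1))\cM$ with
$$
C_w=\frac1{(2^{k-1}-1)!}\prod_p\Big(1-\frac1p\Big)^{2^{k-1}}A_{p,w}.
$$
Here $A_{p,w}$ is the Euler factor at $s=1$. For $p\leq w$ it equals $\sum_{a\geq0}\rho(p^a)^k\sigma^*_p(p^a)p^{-a}=A_p$. For $p>w$ it equals $1+2^{k-1}(1+\chi(p))/(p-1)$, which is $A_p(1+O(p^{-2}))$. Every $A_p$ is positive and $\sum_p\chi(p)/p$ converges, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
It is enough to show that
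\begin{equation}\label{5.2}
\sum_{n\leq x}\big(T^{(k)}_\infty(n)-T^{(k)}_w(n)\big)\ll(w^{-1/4}+o(1))\cM.
\end{equation}
Indeed, we may then apply Lemma \ref{lem5.2}, let $w\to\infty$, and use \eqref{2.2}. The constant is as stated because $4^k(4t)^{-k}2^{tk}=2^k$ for $t=1,2$.

For $k=2$, \eqref{5.2} follows from Proposition \ref{prop5.1} with $\lambda=1$. Let $k\geq3$, and put
$$
\mathcal A=\{n\leq x: n\in\cN,\ \nu(n)\geq3L\},\qquad \|\phi\|_r^r=\frac1{\cM}\sum_{n\in\mathcal A}\rho(n)^k|\phi(n)|^r.
$$
By Proposition \ref{prop4.4}, the integers outside $\mathcal A$ contribute $o(\cM)$ to \eqref{5.2}. By \eqref{2.1}, $\|1\|_r\ll1$. Let $y\in\{w,\infty\}$. Since $3\log2>2$, we have $\|F_y\|=o(\rho(n))$ uniformly on $\mathcal A$. So \eqref{2.3} gives, on $\mathcal A$,
\begin{equation}\label{5.3}
T^{(k)}_y=(4\rho)^k\big(G_y^k+o(1)G_y^{k-1}\big),\qquad G_y^{2k}\ll1+\rho^{-2k}T_y^{(2k)}.
\end{equation}
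Applying \eqref{4.8} to $2k$-tuples with $\lambda=2^{-k}$, we deduce that $\|G_y\|_{2k}\ll1$, with a constant independent of $w$.

Next, separating the pairs of equivalent elements, we have on $\mathcal A$
$$
16\rho^2(G_\infty-G_w)^2=T_{(\infty,\infty)}-2T_{(\infty,w)}+T_{(w,w)}+o\big(\rho^2(G_\infty+G_w)\big).
$$
Multiply by $\rho^{k-2}$ and sum over $\mathcal A$. By the last part of Proposition \ref{prop4.4}, applied to pairs with $\lambda=2^{k-2}$, the sums of the three terms $T$ may be extended to all $n\leq x$ with error $o(\cM)$. Proposition \ref{prop5.1} with the same $\lambda$ then gives
$$
\|G_\infty-G_w\|_2^2\ll w^{-1/2}+o(1).
$$
By Cauchy--Schwarz,
$$
\|G_\infty^k-G_w^k\|_1\leq k\|G_\infty-G_w\|_2\,\|(G_\infty+G_w)^{k-1}\|_2\ll w^{-1/4}+o(1).
$$
In view of \eqref{5.3}, this proves \eqref{5.2}.
\end{proof}

\section{The distribution of $R_t$}\label{sec6}

For $k\geq1$, put
$$
S_k(K)=\sum_{\substack{n\text{ regular}\\ \nu(n)=K}}\binom{R(n)}k,\qquad B_k(K)=\frac x{(\log x)^{tk+1}}\frac{(2^{k-1}L)^K}{K!}.
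$$
Let $K_0=\lfloor tL/\log2\rfloor$, so that $2^{K_0}\asymp(\log x)^t$. By Stirling's formula, for every fixed $k$,
\begin{equation}\label{6.1}
B_k(K_0)\asymp\frac x{\log x}\frac{(L/2)^{K_0}}{K_0!}\asymp\frac{x}{(\log x)^{2t-1+t\delta}\sqrt L}=E_t(x).
\end{equation}

\begin{prop}\label{prop6.1}
For fixed $k\geq1$, uniformly for $K_0-\sqrt L\leq K\leq K_0$, we have $S_k(K)\asymp B_k(K)$.
\end{prop}

\begin{proof}
The upper bound follows from \eqref{2.2} and \eqref{4.7}. For the lower bound, let $\mathcal B$ be the set of $n=mq\leq x$ such that
$$
m\in\cN\text{ is even},\quad x^{1/10}\leq m\leq x^{1/5},\quad\nu(m)=K-1,
$$
and $q>\sqrt x$ is a prime with $q\equiv1\pmod4$. By Selberg's method (see \cite[Section 3]{GSS}), uniformly for $j\asymp\log\log M$,
$$
\#\{m\leq M: m\in\cN,\ \nu(m)=j\}\asymp\frac M{\log M}\frac{(\frac12\log\log M)^{j-1}}{(j-1)!}.
$$
The same holds for even $m$, since doubling an odd element of $\cN$ gives an even one. By partial summation and the prime number theorem for the progression $1\pmod4$,
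\begin{equation}\label{6.2}
|\mathcal B|\asymp\frac x{\log x}\sum_m\frac1m\asymp\frac x{\log x}\frac{(L/2)^K}{K!}.
\end{equation}

Apply Lemma \ref{lem2.1}(i), and then Proposition \ref{prop3.1} with $\alpha$ the indicator of the $\varpi$ of norm exceeding $\sqrt x$. This shows that
\begin{equation}\label{6.3}
\sum_{n\in\mathcal B}\big(T^{(k)}_\infty(n)-T^{(k)}_Q(n)\big)\quad\text{is negligible}.
\end{equation}

For a single primitive $c$ of even norm, the singular series $\fS_Q(c)$ has $\beta_2=2^t$. For odd $p\leq Q$ it has
$$
\beta_p\geq\Big(\frac p{p-1}\Big)^t\Big(1-\frac t{p-\chi(p)}\Big),
$$
and the right side is positive and equal to $1+O(p^{-2})$. Thus $\fS_Q(c)\gg1$. By Lemmas \ref{lem2.1}(i) and \ref{lem4.3}(i) with $k=1$, we get $\sum_{n\in\mathcal B}G_Q(n)\gg|\mathcal B|$.

On $\mathcal B$ we have $\rho(n)=2^K=(\log x)^{t-o(1)}$, whereas $\|F_Q\|\ll(\log x)^{t/10}$. As in the lower bound of \cite{Gou}, we now pass from a first moment to a $k$-th moment by convexity. By \eqref{2.3} and Jensen's inequality,
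$$
\sum_{n\in\mathcal B}T^{(k)}_Q(n)\geq2^{kK}\sum_{n\in\mathcal B}\big(G_Q(n)-o(1)\big)_+^k\gg2^{kK}|\mathcal B|.
$$
Combining this with \eqref{6.2}, \eqref{6.3} and \eqref{2.2}, we obtain $S_k(K)\gg B_k(K)$.
\end{proof}

We can now finish by the argument that was used for $N_1(x;2)$ in \cite{GSS}.

\begin{proof}[Proof of Theorem \ref{th2}]
By \eqref{2.2} and \eqref{4.7}, for all $K\geq1$,
$$
S_k(K)\ll U_k(K)\big(1+L^{O(1)}(0.9)^K\big),\qquad U_k(K)=\frac{x\,h_{K-1}}{(\log x)^{tk+1}}.
$$
We have $U_k(K_0)\asymp E_t(x)$ by \eqref{6.1}, and $U_k(K+1)/U_k(K)=Z/K$. For $k=t$ and $K\geq K_0$, this ratio is at most $\log2+o(1)$. For $k=t+1$ and $K\leq K_0$, it is at least $2\log2+o(1)$. Since $\log2<1<0.9\cdot2\log2$ and $L^{O(1)}(0.9)^{K_0}=o(1)$, summing geometric series gives
$$
\sum_{K\geq K_0}S_t(K)+\sum_{K<K_0}S_{t+1}(K)\ll E_t(x).
$$
For $R\geq t+1$ we have $\binom Rt\leq(t+1)\binom R{t+1}$. Hence
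\begin{equation}\label{6.4}
\sum_{\substack{n\leq x\\R(n)\geq t+1}}\binom{R(n)}t\ll E_t(x).
\end{equation}
This proves the upper bounds for $N_t(x;r)$ when $r\geq t+1$. It also shows that
$$
N_2(x;2)=\sum_{n\leq x}\binom{R_2(n)}2+O(E_2(x)),
$$
so (i) follows from Theorem \ref{th1}.

For the lower bounds, fix $r$ and note that $1_{R=r}\geq\binom Rr-(r+1)\binom R{r+1}$ for all integers $R\geq0$. Take $K=K_0-h$ with $0\leq h\leq\sqrt L$. Then $B_{r+1}(K)/B_r(K)=2^K/(\log x)^t\leq2^{-h}$. By Proposition \ref{prop6.1},
$$
N_t(x;r)\geq S_r(K)-(r+1)S_{r+1}(K)\geq(c-C2^{-h})B_r(K),
$$
where $c,C>0$ depend only on $r$. Choosing $h$ to be a large constant and using \eqref{6.1}, we get $N_t(x;r)\gg E_t(x)$.

Finally, let $t=1$. By \eqref{1.2}, the two differences in (iii) are equal, up to $O(x/(\log x)^2)$, to
$$
\sum_{\substack{n\leq x\\R(n)\geq2}}(R(n)-1)\qquad\text{and}\qquad\sum_{\substack{n\leq x\\R(n)\geq2}}R(n).
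$$
Both sums are at least $N_1(x;2)\gg E_1(x)$, and both are $O(E_1(x))$ by \eqref{6.4}.
\end{proof}

\end{document}
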